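\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\M{{\mathcal M}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Transport by almost every H\"older field]
{Well-posedness and ill-posedness of transport by almost every
H\"older velocity field via Wigner transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide whether the transport equation on $\T^d$, $d\geq 2$, is well posed
for almost every incompressible velocity field of class $C^\alpha_{t,x}$,
in the sense of prevalence, for all $\alpha\neq\frac12$.
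For $\alpha>\frac12$ it is. More precisely, if $u$ is \emph{any} bounded
divergence-free field in $L^2_tH^s_x$ with $s>\frac12$, steady or not, then
the conclusions of the DiPerna--Lions theory hold for $u+v$ for almost every
constant vector $v$. They also hold almost surely for every pointwise
nondegenerate Gaussian field in $C^\alpha$, whatever its correlations.
The proof regards $v$ as a kinetic variable and uses the inverse Wigner
transform to gain almost half a derivative along trajectories.
For $\alpha<\frac12$ we show that almost every field in $C^\alpha_{t,x}$ has
non-unique bounded solutions and dissipates passive scalars anomalously.
\end{abstract}

\maketitle

\section{Introduction}

The transport equation governs a scalar quantity $f(t,x)$, such as the
concentration of a dye, which is carried by a prescribed incompressible
flow. On the torus $\T^d$, $d\geq2$, its Cauchy problem reads
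\begin{equation}\label{eq:TE}
(\partial_t+b\cdot\nabla_x)f=0,\qquad f(0,x)=f_0(x),
\end{equation}
where the \emph{velocity field} $b(t,x)$ satisfies $\dv b=0$. It is the
formal limit as $\kappa\to0$ of
\begin{equation}\label{eq:AD}
(\partial_t+b\cdot\nabla_x)f^\kappa=\kappa\Delta f^\kappa,\qquad
f^\kappa(0,x)=f_0(x).
\end{equation}

Bounded solutions of \eqref{eq:TE} are unique, and conserve their $L^2$
norm, when $b$ has one derivative in $L^1$ or has bounded variation
\cite{DL,Am}. A full derivative is needed. For each $\alpha<1$ there are
$\alpha$-H\"older fields for which uniqueness fails, and for which
$f^\kappa$ loses a fixed part of its $L^2$ norm along a sequence
$\kappa\to0$; see \cite{DEIJ,CCS,EL}, and \cite{AV} for $\alpha<\frac13$.
The second phenomenon is called \emph{anomalous dissipation}.

Those fields are carefully constructed, and our concern is with typical
ones. In the sense of Baire category, uniqueness is typical among
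continuous fields by a theorem of Orlicz \cite{Or}, and among integrable
divergence-free fields by a theorem of Lions \cite{Li}. A residual set may
well be negligible in the sense of measure, so there is a second question:
\begin{quote}
\emph{For which $\alpha$ is \eqref{eq:TE} well posed for almost every
divergence-free field of class $C^\alpha$?}
\end{quote}
One can read ``almost every'' in the translation invariant sense of
prevalence \cite{HSY}, or with respect to a general Gaussian measure.
As far as we know, both versions have been open.

The closest results are recent. Bagnara, Boutros, De Lellis and Mayboroda
\cite{BBDM} exclude anomalous dissipation for random steady fields by
arguments of Sard type, which require $d=2$ or a special geometric
structure. Colombo, Hess-Childs and Rowan \cite{CHR} identify $\frac12$ as
the uniqueness threshold for a class of H\"older fields which are random at
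every scale, and give ill-posed examples below it. In a different direction,
adding the derivative of a fractional Brownian motion of index $H$ to the
field restores uniqueness of trajectories when $\alpha>1-\frac1{2H}$
\cite{CG,GG,Ge}. Such a perturbation is never steady, and the condition
degenerates as the perturbation becomes smooth.

We prove that almost every field is well posed if $\alpha>\frac12$, and that
almost every field is ill posed and anomalously dissipative if
$\alpha<\frac12$. The positive result needs no randomness at small scales.
The rough part of the field is arbitrary, and finitely many random
parameters suffice, for instance the $d$ components of the mean velocity.
It therefore covers steady fields in every dimension, and Gaussian fields
with no homogeneity or decay of correlations.\footnote{We treat only
incompressible fields, and uniqueness is meant in the sense of DiPerna and
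Lions. We do not recover the statements on individual trajectories in the
works just cited.}

The idea behind the positive result comes from the work of Chen, Denlinger
and Pavlovi\'c on Boltzmann's equation \cite{CDP}. They conjugate free
transport to a Schr\"odinger flow by the inverse Wigner transform, and save
half a derivative through a spacetime estimate. Equation \eqref{eq:TE} has no
velocity variable, but it acquires one if we solve it for all the fields
$b=u+v$, $v\in\R^d$, at once:
\begin{equation}\label{eq:kin}
(\partial_t+v\cdot\nabla_x)f=-u\cdot\nabla_xf .
\end{equation}
For free transport the saving is a form of velocity averaging \cite{GLPS}.
We need it along the trajectories of \eqref{eq:kin}, before knowing that they
are unique. We obtain it by induction on the length of the time interval:
as seen from one trajectory, its neighbors move almost freely, and the Wigner
transform can be applied in that moving frame.

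Several other ideas are borrowed. Averaging along trajectories was used by
Champagnat and Jabin \cite{CJ} for Newton's equations with forces in
$H^{3/4}$. Young integration of averaged fields is from \cite{CG}, Lipschitz
estimates off small sets are from \cite{CDL}, and time intervals adapted to
the frequency appear in \cite{BC}. The negative result is proved by a separate
martingale argument, modeled on estimates for white-in-time transport noise
\cite{Ga,GGM}.

\subsection*{Organization of the paper}
Section \ref{sec:main} contains the Wigner transform lemma and the statements.
Section \ref{sec:key} proves the spacetime estimate along rough trajectories.
Well-posedness above $\frac12$ is deduced from it in Section \ref{sec:wp}.
Section \ref{sec:ip} treats exponents below $\frac12$. Standard facts on
generalized flows are collected in Appendix \ref{app}.

\section{Main Results}\label{sec:main}

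\subsection{Notation and preliminaries}

We give $\T^d=(\R/2\pi\Z)^d$ its normalized Lebesgue measure, and time runs
over $[0,1]$. The letters $k,q,\lambda$ denote powers of two. The operator
$\Pi_k$ projects onto the frequencies $k\leq|\xi|<2k$, or $|\xi|<2$ if $k=1$.
A \emph{field} is a bounded Borel vector field on $[0,1]\times\T^d$ which is
divergence-free. For $0<\alpha<1$, $\mathcal V^\alpha$ is the Banach space of
fields in $C^\alpha([0,1]\times\T^d)$.

Solutions of \eqref{eq:TE} are bounded distributional solutions, taken weakly
continuous in time. They exist for all bounded data, as weak limits of
$f^\kappa$. A field has \emph{forward uniqueness} if $f(0)=0$ implies $f=0$,
and \emph{backward uniqueness} if $f(1)=0$ implies $f=0$. It is
\emph{well posed} if it has both. It is \emph{anomalously dissipative} if
\[
\liminf_{\kappa\to0}\|f^\kappa(1)\|_{L^2}<\|f_0\|_{L^2}
\quad\text{for some }f_0\in L^\infty .
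\]

\begin{remark}
A well posed field has a unique measure preserving flow. This flow is
invertible almost everywhere, every solution is constant along it, and there
is no anomalous dissipation. See Lemma \ref{lem:app}.
\end{remark}

A \emph{generalized flow} of $b$ is a probability measure on the integral
curves $\dot X_t=b(t,X_t)$ under which each $X_t$ is uniformly distributed.
It is \emph{deterministic} if the curve $X$ is almost surely a function of
$X_0$.

A Borel subset $S$ of a Banach space is \emph{prevalent} \cite{HSY} if there is
a random element $U$, with compactly supported law, such that for every $b$
one has $b+U\in S$ almost surely. A property which holds on a prevalent set
is said to hold for \emph{almost every} element.

\subsection{Warm-up: Straight lines}

The inverse Wigner transform of $F(y,w)$ is
\begin{equation}
\gamma(x,x')=\int_{\R^d}F\Big(\frac{x+x'}2,w\Big)e^{iw\cdot(x-x')}\,dw .
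\end{equation}
It is a multiple of a unitary map on $L^2(\R^{2d})$. As in \cite{CDP}, it
conjugates free transport to $e^{\frac12it(\Delta_x-\Delta_{x'})}$.
In the variables $y=\frac{x+x'}2$, $h=x-x'$ one has
$\frac12(\Delta_x-\Delta_{x'})=\nabla_y\cdot\nabla_h$. A wave of frequency
$\xi$ in $y$ therefore leaves the diagonal $h=0$ at speed $|\xi|$, and waves
emitted from the diagonal at different times do not overlap. We use this in
the following localized form.

\begin{lemma}\label{lem:wigner}
Let $\psi$ be a Schwartz function with $\hat\psi$ supported in
$\{|\xi|\leq\frac18\}$. Let $\tau>0$ and $r\geq1/k$, and put
\begin{equation}\label{eq:Psi}
\Psi(y,w)=\tau^dr^{-2d}\,|\psi(y/r)\,\psi(\tau w/r)|^2 .
\end{equation}
Let $g,g'$ be trigonometric polynomials with frequencies in
$\{|\xi|\geq k\}$. If $t,t'\in[0,\tau]$ and $|t-t'|>\tau/(kr)$, then
\[
\int_{\R^{2d}}g(y+tw)\,\overline{g'(y+t'w)}\,\Psi(y,w)\,dy\,dw=0 .
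\]
\end{lemma}

\begin{proof}
The inverse Wigner transform of $g(y+tw)\psi(y/r)\psi(\tau w/r)$ is
\[
(r/\tau)^d\sum_{\xi_0}\hat g(\xi_0)\,e^{i\xi_0\cdot y}\,\psi(y/r)\,
\hat\psi\Big(-\frac r\tau(h+t\xi_0)\Big).
\]
Take the Fourier transform in $y$. The term $\xi_0$ is then supported where
$|\xi-\xi_0|\leq\frac1{8r}$ and $|h+t\xi_0|\leq\frac\tau{8r}$, so the sum is
supported in
\[
\Big\{(\xi,h):\ |\xi|\geq\frac k2,\ |h+t\xi|\leq\frac\tau{4r}\Big\}.
\]
The sets belonging to $t$ and $t'$ are disjoint. Both transforms preserve
orthogonality.
\end{proof}

For $r=\tau=1$ the lemma says that a function of frequency $k$, evaluated on
a random line, decorrelates in time $1/k$. Its time integral gains a factor
$k^{-1/2}$. Thus $\nabla u$ can be integrated along almost every line as soon
as $u$ has more than half a derivative.

\subsection{The main result above one half}

\begin{theorem}\label{thm:wp}
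Let $s>\frac12$ and let $u,\sigma_1,\dots,\sigma_m$ be fields in
$L^2(0,1;H^s(\T^d))$. Suppose that $\sigma_1,\dots,\sigma_m$ are H\"older
continuous in $(t,x)$, with some positive exponent, and span $\R^d$ at every
point. Then
\begin{equation}
b_v=u+\sum_{i=1}^mv_i\sigma_i
\end{equation}
is well posed for Lebesgue almost every $v\in\R^m$. In particular $u+v$ is
well posed for almost every $v\in\R^d$.
\end{theorem}

\begin{corollary}\label{cor:gauss}
Let $\alpha>\frac12$ and let $b$ be a Gaussian random field, not necessarily
centered, with paths in $\mathcal V^\alpha$. If the covariance matrix of
$b(t,x)$ is invertible for each $(t,x)$, then $b$ is almost surely well posed.
\end{corollary}

\begin{remark}
The exceptional set of parameters does not depend on $f_0$. Note also that
$u(t,x)+v$ differs from the Galilean transform $u(t,x-tv)+v$, which has no
effect on well-posedness.
\end{remark}

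\subsection{The main result below one half}

\begin{theorem}\label{thm:ip}
Let $d\geq2$ and $0<\alpha<\frac12$. There is a random field $U$, with values
in a compact subset of $\mathcal V^\alpha$, with the following property. For
every $b\in\mathcal V^\alpha$, almost surely $b+U$ is anomalously dissipative
and has neither forward nor backward uniqueness.
\end{theorem}

By Fubini's theorem, the exponent $\frac12$ cannot be lowered in Theorem
\ref{thm:wp} or Corollary \ref{cor:gauss}. For $d\geq3$ this remains so for
steady fields.

\begin{corollary}\label{cor:steady}
If $d\geq3$ and $0<\alpha<\frac12$, there is a steady $u\in\mathcal V^\alpha$
such that forward uniqueness fails for $u+v$ for almost every $v\in\R^d$.
\end{corollary}

\subsection{Interpretation in terms of prevalence}

We have $C^\alpha\subset H^s$ for $s<\alpha$, and the sets of fields in
question are Borel by Lemma \ref{lem:app}. For $\alpha>\frac12$ take $U$ to be
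a constant vector, uniformly distributed in the unit ball. The two theorems
then answer the question of the introduction.

\begin{corollary}
Let $d\geq2$. If $\frac12<\alpha<1$, then almost every field in
$\mathcal V^\alpha$ is well posed, and so is almost every field in the subspace
of steady fields. If $0<\alpha<\frac12$, then almost every field in
$\mathcal V^\alpha$ is anomalously dissipative and has non-unique solutions.
\end{corollary}

We do not decide the case $\alpha=\frac12$. For steady fields below $\frac12$
we prove only Corollary \ref{cor:steady}, and no prevalence statement.

\section{The key proposition}\label{sec:key}

We work under the hypotheses of Theorem \ref{thm:wp}. Let $\sigma$ be the matrix
with columns $\sigma_i$, and let $\beta$ be its H\"older exponent. We may assume
$s\leq\frac34$. Put
\[
\mu=s-\tfrac12,\qquad c=\min\Big(\frac\mu{10},\frac\beta2\Big),\qquad
\theta_n=(1+c)^{-n},
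\]
and fix $n_*$ with $\theta_{n_*}\leq\mu/2$. Then fix $\eta>0$ so small that
\begin{equation}\label{eq:pn}
p_n:=\tfrac12(1-2\eta)^n\geq\tfrac12(1-\mu)\qquad\text{for }n\leq n_*+1 .
\end{equation}
In particular $\eta\leq\mu/2$. Let $\mathcal F$ be the list of scalar entries of
$u$ and $\sigma$, and define the additive set function
\[
E(I)=\sum_{F\in\mathcal F}\int_I\|F(t)\|_{H^s}^2\,dt .
\]

Let $(P_v)$ be any Borel family such that $P_v$ is a generalized flow of $b_v$
for almost every $v$. Consider the measure $P=P_v(dX)\,dv$ on pairs $(X,v)$. Then
\begin{equation}\label{eq:leb}
(X_t,v)\text{ is distributed according to Lebesgue measure, for each }t .
\end{equation}
Write $\Omega_R=\{(X,v):|v|\leq R\}$. Constants $C$ may depend on $R$ and on
the data above, but not on time intervals or frequencies.

For a finite measure $Q$ on continuous curves $Y:I\to\T^d$, let $A(Q,I,k)$ be
the best constant in the spacetime estimate
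\begin{equation}\label{eq:A}
\Big\|\int_IG(t,Y_t)\,dt\Big\|_{L^2(Q)}\leq A\,\|G\|_{L^2(I\times\T^d)}
\qquad\text{for all }G=\Pi_kG .
\end{equation}
We write $A(\Gamma,I,k)$ when $Q$ is the law of $X$ under the restriction of
$P$ to $\Gamma$. If the law of each $Y_t$ has density at most $D$, then the
Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:triv}
A(Q,I,k)\leq(D|I|)^{1/2}.
\end{equation}

\begin{proposition}\label{prop:key}
For each $0\leq n\leq n_*$ there is $\varepsilon_n>0$ with the following
property. For all $R$ and $k$, and every interval $I\subset[0,1]$ with
$|I|\leq k^{-\theta_n}$, there is a Borel set $\Gamma\subset\Omega_R$ such that
\begin{equation}
P(\Omega_R\setminus\Gamma)\leq Ck^{-\varepsilon_n}E(I),\qquad
A(\Gamma,I,k)\leq Ck^{-p_n}.
\end{equation}
\end{proposition}

\begin{remark}
The functions $G$ in \eqref{eq:A} depend arbitrarily on time, even when the
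fields are steady. The estimate is therefore invariant under time-dependent
translations of $G$, and the induction relies on this.
\end{remark}

\subsection*{Proof of Proposition \ref{prop:key}}

The case $n=0$ is \eqref{eq:triv}, with $\Gamma=\Omega_R$. The passage from
$n$ to $n+1$ takes three steps.

\subsection*{Comparison of Curves}

Let $I=[t_0,t_0+\tau]\subset[0,1]$, and set
\[
\|\phi\|_I^2=\frac1\tau\int_I|\phi|^2+\tau^{2\eta}\iint_{I^2}
\frac{|\phi(t)-\phi(t')|^2}{|t-t'|^{2+2\eta}}\,dt\,dt',\qquad
[g]_I=\Big\|\int_{t_0}^{\,\cdot}g\,\Big\|_I .
\]
After rescaling $I$ to $(0,1)$, the first is the norm of $H^{1/2+\eta}$, and the
second is equivalent to the $H^{-1/2+\eta}$ norm of $\tau g$. Hence, for
Lipschitz $\phi$ and $g\in L^2(I)$,
\begin{equation}\label{eq:young}
\begin{gathered}
\|\phi\|_I\leq C\sup_I(|\phi|+\tau|\dot\phi|),\qquad
\Big|\int_Ig\Big|\leq C[g]_I,\\
[\phi g]_I\leq C_*\|\phi\|_I[g]_I .
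\end{gathered}
\end{equation}
For the last bound, recall that multiplication by an element of $H^{1/2+\eta}$
is bounded on $L^2$ and on $H^{1/2+\eta}$. It is then bounded on $H^{1/2-\eta}$
by interpolation, and on $H^{-1/2+\eta}$ by duality.

We abbreviate $t\mapsto G(t,Y_t)$ to $G(Y)$. For $G=\Pi_kG$ define
\[
\M_kG(Y)=\sum_{\nu\in\mathbb N_0^d}\frac{(C_*/k)^{|\nu|}}{\nu!}\,
[\partial_x^\nu G(Y)]_I .
\]
Below, $Y'-Y$ denotes the difference of any two lifts to $\R^d$.

\begin{lemma}\label{lem:M}
Let $G=\Pi_kG\in L^2(I\times\T^d)$.

\textup{(a)} If $Y,Y'$ are Lipschitz curves, then
\[
[G(Y')-G(Y)]_I\leq\min(1,k\|Y'-Y\|_I)\,\big(\M_kG(Y)+\M_kG(Y')\big).
\]
If $\|Y'-Y\|_I\leq1/k$, then also $[G(Y')]_I\leq\M_kG(Y)$.

\textup{(b)} If the law of each $Y_t$ under $Q$ has density at most $D$, then
\[
\|\M_kG\|_{L^2(Q)}\leq C_D\,A(Q,I,k)^{1-2\eta}\,\|G\|_{L^2(I\times\T^d)} .
\]
\end{lemma}

\begin{proof}
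(a) Put $e=Y'-Y$. If $k\|e\|_I>1$, use the triangle inequality. Otherwise expand
$G(Y')=\sum_\nu\partial^\nu G(Y)e^\nu/\nu!$. This series converges in $L^2(I)$,
since $G(t,\cdot)$ is a trigonometric polynomial of bounded degree. By
\eqref{eq:young},
$[\partial^\nu G(Y)e^\nu]_I\leq(C_*\|e\|_I)^{|\nu|}[\partial^\nu G(Y)]_I$,
and both claims follow.

(b) Let $A=A(Q,I,k)$. By \eqref{eq:A} and \eqref{eq:triv},
\[
\Big\|\int_t^{t+h}G(Y)\Big\|_{L^2(Q)}^2\leq\min(A^2,Dh)\,
\|G\|^2_{L^2([t,t+h]\times\T^d)} .
\]
The integral in $t$ of the last factor is at most $h\|G\|_{L^2}^2$. Since
$\tau\leq1$ and $A^2\leq D$, we get
\[
\int[G(Y)]_I^2\,dQ\leq\Big(A^2+2\int_0^\infty\frac{\min(A^2,Dh)}{h^{1+2\eta}}\,dh
\Big)\|G\|_{L^2}^2\leq C_DA^{2-4\eta}\|G\|_{L^2}^2 .
\]
Apply this to $\partial^\nu G$, whose norm is at most
$(2k)^{|\nu|}\|G\|_{L^2}$, and sum over $\nu$.
\end{proof}

\subsection*{Lipschitz Constant Along a Trajectory}

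For $1\leq K\leq\infty$ let
\[
\Lambda_{I,K}(X)=\sum_{F\in\mathcal F}\sum_q\min(q,K)\,\M_q\Pi_qF(X).
\]
We have $\|\Pi_qF\|_{L^2(I\times\T^d)}\leq q^{-s}E(I)^{1/2}$. By \eqref{eq:leb},
it follows that $F(X)=\sum_q\Pi_qF(X)$ in $L^2(0,1)$ for every
$F\in\mathcal F$, outside a $P$-null set. We discard this set, together with the
pairs for which $X$ is not an integral curve of $b_v$. Since
$\min(1,qa)\leq\min(q,K)(a+1/K)$ for $a\geq0$, Lemma \ref{lem:M}(a) gives
\begin{equation}\label{eq:lusin}
[b_v(X')-b_v(X)]_I\leq C\big(\Lambda_{I,K}(X)+\Lambda_{I,K}(X')\big)
\Big(\|X'-X\|_I+\frac1K\Big)
\end{equation}
for all $(X,v),(X',v')\in\Omega_R$ at which $\Lambda_{I,K}$ is finite.

\begin{lemma}\label{lem:Lambda}
Assume Proposition \ref{prop:key} for some $n\leq n_*$. For every $R$ and every
interval $I$ of length $\tau$ there is $\Gamma'\subset\Omega_R$ with
$P(\Omega_R\setminus\Gamma')\leq C\tau^{\varepsilon_n}E(I)$ such that:

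\textup{(a)} if $q>1/\tau$ and $I$ is cut into
$N_q=\lceil\tau q^{\theta_n}\rceil$ equal intervals $J$, then
$A(\Gamma',J,q)\leq Cq^{-p_n}$ for each $J$;

\textup{(b)} $\|\Lambda_{I,K}\|_{L^2(\Gamma')}^2\leq
C\tau^{\mu}(1+\tau K^{\theta_n})E(I)$ for all finite $K$;

\textup{(c)} if $n=n_*$, then
$\|\Lambda_{I,\infty}\|_{L^2(\Gamma')}^2\leq C\tau^{\mu/2}E(I)$.
\end{lemma}

\begin{proof}
Let $\Gamma'$ be the intersection of the sets given by the proposition for all
the pairs $(J,q)$ in (a). Its complement in $\Omega_R$ has measure at most
$C\sum_{q>1/\tau}q^{-\varepsilon_n}E(I)\leq C\tau^{\varepsilon_n}E(I)$.

We bound each term of $\Lambda_{I,K}$ in $L^2(\Gamma')$ by Lemma
\ref{lem:M}(b). By \eqref{eq:triv}, the frequencies $q\leq1/\tau$ contribute at
most
\[
C\tau^{\frac12-\eta}\sum_{q\leq1/\tau}q^{1-s}E(I)^{1/2}
\leq C\tau^{\mu-\eta}E(I)^{1/2}\leq C\tau^{\mu/2}E(I)^{1/2}.
\]
For $q>1/\tau$, part (a) and the Cauchy--Schwarz inequality give
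$A(\Gamma',I,q)\leq CN_q^{1/2}q^{-p_n}$. By \eqref{eq:pn} we have
$1-s-p_{n+1}\leq-\mu/2$. These frequencies thus contribute at most
\[
C\sum_{q>1/\tau}q^{-\mu/2}\min(1,K/q)\,(1+\tau q^{\theta_n})^{1/2}E(I)^{1/2}.
\]
As $\theta_n\leq1$, we have
$\min(1,K/q)^2(1+\tau q^{\theta_n})\leq1+\tau K^{\theta_n}$, which proves (b).
If $n=n_*$, then $(1+\tau q^{\theta_n})^{1/2}\leq2q^{\mu/4}$, which proves (c).
\end{proof}

\subsection*{Inductive Step}

Assume the proposition for some $n<n_*$, and let $I=[t_0,t_0+\tau]$. We may
suppose that
\[
k^{-\theta_n}<\tau\leq k^{-\theta_{n+1}},
\]
because shorter intervals are covered by the hypothesis. We may also suppose
that $k$ is large, hence $\tau$ small, because bounded $k$ are covered by
\eqref{eq:triv}. Put $N=\lceil\tau k^{\theta_n}\rceil$ and $r=N/k$. Then
\begin{equation}\label{eq:Nr}
k>1/\tau,\qquad N\leq2\tau^{-c},\qquad 1/k\leq r\leq2\tau .
\end{equation}

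Take $\Gamma'$ from Lemma \ref{lem:Lambda} with $R'=R+2\sqrt m$ in place of $R$,
and let $\Gamma''=\Gamma'\cap\{\Lambda_{I,k}\leq\tau^{2c}\}$. Chebyshev's
inequality gives
\[
P(\Omega_{R'}\setminus\Gamma'')\leq C(\tau^{\varepsilon_n}+\tau^{\mu-5c})E(I)
\leq Ck^{-\varepsilon_{n+1}}E(I),
\]
where $\varepsilon_{n+1}=\theta_{n+1}\min(\varepsilon_n,\mu/2)$.

Tile $\T^d\times\R^m$ by equal boxes $B$, with side between $r/2$ and $r$ in $x$
and side $r/\tau$ in $v$. Consider only the boxes which meet $\{|v|\leq R\}$;
they lie in $\{|v|\leq R'\}$. Let $\Gamma_B$ be the set of $(X,v)\in\Gamma''$
with $(X_{t_0},v)\in B$, and call $B$ \emph{good} if
$P(\Gamma_B)\geq\frac12|B|$. Define
\[
\Gamma=\Omega_R\cap\bigcup_{B\text{ good}}\Gamma_B .
\]
By \eqref{eq:leb}, at least half of the mass of every other box lies outside
$\Gamma''$. So $P(\Omega_R\setminus\Gamma)\leq2P(\Omega_{R'}\setminus\Gamma'')$,
and it remains to bound $A(\Gamma,I,k)$.

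We first show that trajectories from one box move almost freely relative to
each other. For $(X,v),(X',v')\in\Gamma_B$ write
\[
X'_t=X_t+y+(t-t_0)w+e_t,
\]
where
\begin{equation}\label{eq:yw}
y=X'_{t_0}-X_{t_0},\qquad w=\sigma(t_0,X_{t_0})(v'-v).
\end{equation}
The lifts are chosen so that $|y|+\tau|w|\leq C_1r$. Then $e_{t_0}=0$ and
\[
\dot e=b_v(X')-b_v(X)+\big(\sigma(t,X'_t)-\sigma(t_0,X_{t_0})\big)(v'-v).
\]
The fields are bounded, so $|X'_t-X_{t_0}|\leq C\tau$ and the last term is at
most $C\tau^{\beta}r/\tau$. From \eqref{eq:young} and \eqref{eq:lusin} we get
\[
\|e\|_I\leq C\tau^{2c}(r+\|e\|_I)+C\tau^\beta r .
\]
Since $\tau$ is small and $\beta\geq2c$, \eqref{eq:Nr} yields
\begin{equation}\label{eq:rigid}
\|e\|_I\leq C\tau^{2c}r\leq C\tau^c/k\leq1/k .
\end{equation}
Let $G=\Pi_kG$, and write $X^{y,w}_t=X_t+y+(t-t_0)w$. By \eqref{eq:rigid} and
Lemma \ref{lem:M}(a),
\begin{equation}\label{eq:dom}
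\Big|\int_IG(X')\Big|\leq C\,\M_kG(X^{y,w}).
\end{equation}

Fix $\psi$ as in Lemma \ref{lem:wigner} with $|\psi|\geq1$ on the ball of radius
$C_1$, and let $\Psi$ be given by \eqref{eq:Psi}. The matrix $\sigma\sigma^T$ is
uniformly positive definite. Hence, for fixed $(X,v)\in\Gamma_B$, the map
$(X'_{t_0},v')\mapsto(y,w)$ in \eqref{eq:yw} sends Lebesgue measure on $B$ to a
measure with density at most $C|B|\Psi$. Square \eqref{eq:dom}, integrate over
$(X',v')\in\Gamma_B$ and use \eqref{eq:leb}:
\[
\int_{\Gamma_B}\Big|\int_IG(X')\Big|^2dP\leq
C|B|\int\M_kG(X^{y,w})^2\,\Psi(y,w)\,dy\,dw .
\]
For good $B$, average this inequality over $(X,v)\in\Gamma_B$, and then sum over
$B$. The result is
\begin{equation}\label{eq:transfer}
\Big\|\int_IG(X)\Big\|_{L^2(\Gamma)}\leq C\|\M_kG\|_{L^2(Q)},
\end{equation}
where $Q$ is the law of $X^{y,w}$ under $P|_{\Gamma''}\otimes\Psi\,dy\,dw$.

Finally, cut $I$ into $N$ equal intervals $J$ and put $T_J=\int_JG(X^{y,w})$.
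Each $J$ has length $\tau/(kr)$. For fixed $X$, apply Lemma \ref{lem:wigner} to
the functions $G(t,X_t+\cdot)$. It shows that $T_J$ and $T_{J'}$ are orthogonal
in $L^2(\Psi\,dy\,dw)$ unless $J$ and $J'$ are equal or adjacent. For fixed
$(y,w)$, apply Lemma \ref{lem:Lambda}(a) to $G(t,x+y+(t-t_0)w)$, which has the
same frequencies and the same norm as $G$. Since $\int\Psi\leq C$, the two facts
together give
\[
\Big\|\sum_JT_J\Big\|_{L^2(Q)}^2\leq3\sum_J\|T_J\|_{L^2(Q)}^2
\leq Ck^{-2p_n}\|G\|^2_{L^2(I\times\T^d)} .
\]
Thus $A(Q,I,k)\leq Ck^{-p_n}$. The time marginals of $Q$ have bounded density,
by \eqref{eq:leb}. Now \eqref{eq:transfer} and Lemma \ref{lem:M}(b) give
$A(\Gamma,I,k)\leq Ck^{-p_{n+1}}$, and the proposition is proved. \qed

\section{Proof of Theorem \ref{thm:wp}}\label{sec:wp}

The hypotheses are invariant under time reversal, so it is enough to prove
forward uniqueness. By Lemma \ref{lem:app}(a) we must show that, for almost
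every $v$, all generalized flows of $b_v$ are deterministic.

The pairs $(v,P')$ such that $P'$ is a generalized flow of $b_v$ form a Borel
set, and every $v$ occurs. Being deterministic is also a Borel condition. Indeed,
it says that the upper semicontinuous functions
\[
P'\mapsto\inf_{g\in C(\T^d)}\int|e^{i\xi\cdot X_t}-g(X_0)|^2\,dP',
\qquad\xi\in\Z^d,\ t\in\mathbb Q\cap[0,1],
\]
all vanish. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke}, a Borel
subset of a product of Polish spaces admits a universally measurable selection
over its projection. Hence there is a Borel family $(P_v)$ such that, for almost
every $v$, $P_v$ is a generalized flow of $b_v$ and is non-deterministic whenever
$b_v$ has a non-deterministic generalized flow. We apply Section \ref{sec:key} to
this family.

Fix $R$, and let $C_2$ be the constant in \eqref{eq:lusin}. Cut $[0,1]$ into
intervals $I$ of length $\tau=2^{-j}$. Let $S_j\subset\Omega_R$ be the set on
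which $\Lambda_{I,\infty}\leq1/(4C_2)$ for all these $I$. Lemma
\ref{lem:Lambda}(c) and the additivity of $E$ give
\[
P(\Omega_R\setminus S_j)\leq C(\tau^{\varepsilon_{n_*}}+\tau^{\mu/2})E([0,1]).
\]
This is summable in $j$. So almost every element of $\Omega_R$ lies in $S_j$
for all large $j$.

Take two such elements $(X,v)$ and $(X',v)$ with $X_0=X_0'$, and choose $j$ with
both in $S_j$. If the curves agree at the left endpoint of one of the intervals
$I$, then \eqref{eq:lusin} gives
\[
\|X'-X\|_I=[b_v(X')-b_v(X)]_I\leq\tfrac12\|X'-X\|_I ,
\]
so they agree on $I$. It follows that $X=X'$. Thus $(X,v)\mapsto(X_0,v)$ is
injective on a set of full measure in $\Omega_R$. Hence $P_v$ is deterministic
for almost every $|v|\leq R$. By the choice of $P_v$, and since $R$ is
arbitrary, the theorem follows. \qed

\begin{proof}[Proof of Corollary \ref{cor:gauss}]
Write $z=(t,x)$. By Fernique's theorem $\E\|b\|_{C^\alpha}^2<\infty$, so the
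covariance is continuous. By compactness there are finitely many points $z_i$
such that, for each $z$, one of the matrices $\operatorname{Cov}(b(z),b(z_i))$ is
invertible. Let $v_1,\dots,v_m$ be an orthonormal basis for the span of the
centered components of the $b(z_i)$, and put $\sigma_l=\E[v_lb]\in\mathcal
V^\alpha$. Then $\operatorname{Cov}(b(z),b(z_i))=\sigma(z)\sigma(z_i)^T$, so
$\sigma$ has rank $d$ everywhere. The field $u=b-\sigma v$ is independent of the
standard Gaussian vector $v$. Condition on $u$ and apply Theorem \ref{thm:wp}.
\end{proof}

\section{Proof of Theorem \ref{thm:ip}}\label{sec:ip}

In this section $c=\min\big(\frac{\alpha^2}2,\frac{1-2\alpha}5\big)$, and
$\|\cdot\|$ is the norm of $L^2(\T^d)$.

Fix a smooth divergence-free $W$ on $\R^d$, supported in the unit ball, with
linearly independent components. A sum of disjointly supported vortices in the
coordinate planes will do. Cut $\T^d$ into $k^d$ equal cubes. Choose a uniform
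point $y_l$ in each cube and a uniform sign $\zeta_l$, all independent, and let
$\Xi_k(x)=\sum_l\zeta_lW(k(x-y_l))$, periodized. This field is divergence-free,
and
\begin{equation}\label{eq:Xi}
|\nabla^i\Xi_k|\leq C_ik^i,\qquad\E\,\Xi_k(x)=0,\qquad
\E\,\Xi_k(x)\otimes\Xi_k(x)=\Sigma,
\end{equation}
where $\Sigma=(2\pi)^{-d}\int W\otimes W$ is constant and invertible. Let
$\Xi_{k,j}$ be copies of $\Xi_k$, independent over all $k$ and $j$. Take
$\chi\in C_c^\infty(0,1)$, symmetric about $\frac12$, with integral one. Put
\[
a_k=k^{-\alpha-c},\qquad\ell_k=\lceil k^{1+c}\rceil^{-1},
\]
\begin{equation}
U=\sum_kU_k,\qquad
U_k(t,x)=a_k\sum_{0\leq j<1/\ell_k}\chi(t/\ell_k-j)\,\Xi_{k,j}(x).
\end{equation}
The norm of $U_k$ in $C^{\alpha'}_{t,x}$ is at most $Ca_kk^{(1+c)\alpha'}$. This
is summable for some $\alpha'>\alpha$, so $U$ takes values in a compact subset of
$\mathcal V^\alpha$.

\begin{proposition}\label{prop:reg}
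Let $b\in\mathcal V^\alpha$ and $|f_0|\leq1$, and let $f^\kappa$ solve
\eqref{eq:AD} with the field $b+U$. Then
\[
\E\int_0^1\|\Pi_\lambda f^\kappa(t)\|^2\,dt\leq C\lambda^{-c},
\]
where $C$ does not depend on $\lambda$, $\kappa>0$ or $f_0$.
\end{proposition}

\begin{proof}
\emph{Reductions.} We may assume that $f_0$ is real and $\lambda$ is large. We may
also assume $\kappa<\lambda^{c-2}$, since otherwise the claim follows from
$2\kappa\int\|\nabla f^\kappa\|^2dt\leq1$. Choose $k$ with
$\lambda\leq k^{1-c/2}\leq2\lambda$, and write $a=a_k$, $\ell=\ell_k$. Then
$\kappa\ell\leq Ck^{-3+c}$.

The field $\tilde b=b+U-U_k$ is independent of $U_k$ and bounded in $C^\alpha$
by a deterministic constant. We condition on it. We also mollify it in $x$. This
is harmless, because our bounds involve only its $C^\alpha$ norm, and $f^\kappa$
depends continuously on the field for fixed $\kappa$. By the Feynman--Kac
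formula, $f^\kappa(t)$ is the average over a Brownian motion $B$ of
$f_0\circ X_t^{-1}$, where $X_t$ is the measure preserving flow of
\[
dX=(\tilde b+U_k)(t,X)\,dt+\sqrt{2\kappa}\,dB .
\]
Outside an event of probability at most $Ck^2\exp(-k^{1-3c}/C)\leq Ck^{-c}$, the
path $\sqrt{2\kappa}B$ oscillates by at most $k^{-1-c}$ on each step
$[j\ell,(j+1)\ell]$. By Jensen's inequality it suffices to fix such a path and to
prove the bound $Ck^{-c}$ for $f(t)=f_0\circ X_t^{-1}$. From now on $\E$ averages
over $U_k$ only.

Let $\Phi_j$ be the flow map over step $j$. Put $S_jg=g\circ\Phi_j^{-1}$,
$f_j=f(j\ell)$ and $\bar f_j=\E f_j$. The $S_j$ are independent unitary
operators, so $\bar f_{j+1}=\E S_j\bar f_j$. During one step every trajectory
moves by at most $Ck^{-1-c}$.

\emph{The fluctuation.} Fix $n$ and $\varphi\in L^2$. Put $\varphi_n=\varphi$, and
for $j<n$ let
\[
\varphi_j=\E[\varphi_{j+1}\circ\Phi_j],\qquad
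h_j=\varphi_{j+1}\circ\Phi_j-\varphi_j .
\]
Then $\langle f_j,\varphi_j\rangle$ is a martingale with increments
$\langle f_j,h_j\rangle$, and $h_j$ is independent of $f_j$. The point $\Phi_j(x)$
depends only on the random variables of the cubes within distance $C/k$ of $x$.
Hence the centered variables $h_j(x)$ and $h_j(x')$ are independent when
$|x-x'|>C'/k$. As $|f_j|\leq1$, it follows that
\[
\E|\langle f_j,h_j\rangle|^2\leq Ck^{-d}\,\E\|h_j\|^2
=Ck^{-d}\big(\|\varphi_{j+1}\|^2-\|\varphi_j\|^2\big).
\]
The sum over $j$ telescopes, and gives
$\E|\langle f_n-\bar f_n,\varphi\rangle|^2\leq Ck^{-d}\|\varphi\|^2$. Summing over
Fourier modes and using $d\geq2$, we obtain
\begin{equation}\label{eq:fluct}
\E\|\Pi_\lambda(f_n-\bar f_n)\|^2\leq C(\lambda/k)^d\leq Ck^{-c}.
\end{equation}

\emph{The mean.} Put
\[
D_j=\E\|S_j\bar f_j-\bar f_{j+1}\|^2=\|\bar f_j\|^2-\|\bar f_{j+1}\|^2,
\]
so that $\sum_jD_j\leq1$. Fix $j$, write $\Xi=\Xi_{k,j}$, and let $\Phi^0$ be the
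deterministic flow map over step $j$ with $U_k$ removed. Let $\delta$ be the
largest distance, during this step, between the two trajectories issued from $x$.
Then $\delta\leq C\ell(\delta^\alpha+a)$. Since $2c\leq\alpha^2$, we have
$(a\ell)^\alpha\leq ak^{-c}$, and therefore $\delta\leq Ca\ell$. Along either
trajectory $\Xi$ equals $\Xi(x)+O(k^{-c})$. Subtracting the two equations gives
\begin{equation}\label{eq:kick}
\Phi_j(x)-\Phi^0(x)=a\ell\,\big(\Xi(x)+O(k^{-c})\big).
\end{equation}

Let $g=\Sigma^{-1}\nabla\Delta^{-1}\Pi_\lambda\bar f_j$ and $\phi=\Xi\cdot g$. Then
$\|g\|\leq C\lambda^{-1}\|\Pi_\lambda\bar f_j\|$. By \eqref{eq:Xi} and
$\dv\Xi=0$,
\begin{equation}\label{eq:test}
\E\phi=0,\qquad\E[\Xi\cdot\nabla\phi]=\dv(\Sigma g)=\Pi_\lambda\bar f_j .
\end{equation}
Put $M(x)=\sum_{i\leq2}k^{-i}\sup_{|z|\leq1/k}|\nabla^ig(x+z)|$. The frequencies
of $g$ are at most $2k$, so its Taylor series gives $\|M\|\leq C\|g\|$. Within
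distance $1/k$ of $x$ we have $|\nabla^i\phi|\leq Ck^iM(x)$ for $i\leq2$. Both
$\Phi_j(x)$ and $\Phi^0(x)$ are within $Ck^{-1-c}$ of $x$, so \eqref{eq:kick}
implies
\[
\phi\circ\Phi_j-\phi\circ\Phi^0=a\ell\,\Xi\cdot\nabla\phi+O(a\ell k^{1-c}M).
\]
Together with \eqref{eq:test} this yields
\begin{align*}
\E\langle S_j\bar f_j-\bar f_{j+1},\phi\rangle
&=\E\langle\bar f_j,\phi\circ\Phi_j-\phi\circ\Phi^0\rangle\\
&=a\ell\|\Pi_\lambda\bar f_j\|^2+O(a\ell k^{1-c}\|g\|).
\end{align*}
The left side is at most $CD_j^{1/2}\|g\|$. Hence
\[
\|\Pi_\lambda\bar f_j\|\leq\frac{CD_j^{1/2}}{a\ell\lambda}+\frac{Ck^{1-c}}\lambda .
\]
Now $a^2\ell\lambda^2\geq k^{1-2\alpha-4c}/C\geq k^c/C$, so
\begin{equation}\label{eq:mean}
\ell\sum_j\|\Pi_\lambda\bar f_j\|^2\leq\frac C{a^2\ell\lambda^2}+Ck^{-c}
\leq Ck^{-c}.
\end{equation}

If $t$ lies in step $j$, then $\|\Pi_\lambda(f(t)-f_j)\|\leq C\lambda k^{-1-c}$.
This follows from the bound on displacements, by testing against functions of
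frequency $\lambda$. With \eqref{eq:fluct} and \eqref{eq:mean}, the proof is
complete.
\end{proof}

We now deduce the theorem. Let $T^\kappa_t$ be the solution operator of
\eqref{eq:AD} for $b+U$; it is a contraction on $L^2$. Let $L$ be a power of two,
let $\mathcal N\subset\Z^d$ have $L^{d+1}$ elements, and put
$e_\xi=e^{i\xi\cdot x}$. The projection $\Pi_{<L}=\sum_{\lambda<L}\Pi_\lambda$ has
rank at most $CL^d$, so
$\sum_{\xi\in\mathcal N}\|\Pi_{<L}T^\kappa_te_\xi\|^2\leq CL^d$. Proposition
\ref{prop:reg} controls the remaining frequencies. Since norms decrease in time,
\[
\E\,\frac1{|\mathcal N|}\sum_{\xi\in\mathcal N}\|T_1^\kappa e_\xi\|^2
\leq CL^{-1}+CL^{-c}
\]
uniformly in $\kappa$. Apply Fatou's lemma along a sequence $\kappa\to0$, and then
let $L\to\infty$. We find that almost surely
\[
\inf_{\xi\in\Z^d}\,\liminf_{\kappa\to0}\|T_1^\kappa e_\xi\|=0 .
\]
Taking real or imaginary parts, we see that $b+U$ is anomalously dissipative.

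A weak limit of the corresponding $f^\kappa$ is a solution $f$ of \eqref{eq:TE}
with $\|f(1)\|<\|f(0)\|$. Solving backward from $f(1)$ by vanishing diffusivity
gives a solution whose norm at time $0$ is at most $\|f(1)\|$. The two solutions
differ, so backward uniqueness fails. The law of $U$ is invariant under
$U(t)\mapsto-U(1-t)$. Applying the same argument to $-b(1-t)$ shows that forward
uniqueness fails too. \qed

\begin{proof}[Proof of Corollary \ref{cor:steady}]
Write $x=(x_1,x')$ and $v=(v_1,v')$, and let $U$ be the field above in dimension
$d-1$. It vanishes at times $0$ and $1$. So $u(x)=(0,U(x_1,x'))$, extended by zero
for $x_1\notin[0,1]$, is a steady field in $\mathcal V^\alpha$. Theorem
\ref{thm:ip} holds equally with $W/v_1$ in place of $W$. By Fubini's theorem we can
thus fix $U$ so that, for almost every $v$, the field $(U+v')/v_1$ has neither
forward nor backward uniqueness.

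Suppose $v_1>0$. Let $\Theta(x_1,x')$ be a nonzero solution for this field, with
$x_1\in[0,1]$ as time and $\Theta(0,\cdot)=0$. Extend it by zero to
$x_1\in[-1,0]$. Then $\mathbf 1_{(-1,0)}(x_1-v_1t)\,\Theta(x)$ solves
\eqref{eq:TE} for $u+v$ on $[0,1/v_1]$. It vanishes initially but not identically.
For $v_1<0$, argue in the same way with a solution vanishing at $x_1=1$. For a
steady field, forward uniqueness on $[0,1]$ would imply forward uniqueness on every
bounded interval, so the claim follows.
\end{proof}

\appendix
\section{Generalized Flows and Well Posed Fields}\label{app}

The facts below are known; see \cite{Am,AC,BoC}. We use the superposition
principle \cite{AC}: if $b$ is a field and $g\geq0$ is a solution of
\eqref{eq:TE}, then there is a finite measure on integral curves of $b$ under
which $X_t$ has law $g(t)\,dx$ for every $t$. The case $g=1$ shows that
generalized flows exist.

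\begin{lemma}\label{lem:app}
\textup{(a)} A field has forward uniqueness if and only if all of its generalized
flows are deterministic.

\textup{(b)} A well posed field has exactly one generalized flow. Under it, $X_0$
and $X_t$ determine each other, and every solution satisfies
$f(t,X_t)=f_0(X_0)$ almost surely. The field is not anomalously dissipative.

\textup{(c)} Forward uniqueness, backward uniqueness and anomalous dissipation each
define a Borel subset of $\mathcal V^\alpha$, already for the topology of uniform
convergence.
\end{lemma}

\begin{proof}
(a) Suppose that all generalized flows are deterministic. Let $f$ be a real
solution with $f(0)=0$ and $|f|\leq1$, and let $P^\pm$ represent
$\frac12(1\pm f)$. Their sum is a generalized flow, so it is carried by the graph
of a map $X_0\mapsto X$. The measures $P^\pm$ are carried by the same graph and
have the same initial law. Hence they coincide, and $f=0$.

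Conversely, let $P$ be a non-deterministic generalized flow. For some $t$ and some
real continuous $\varphi$, the variable
$g=\varphi(X_t)-\E[\varphi(X_t)\,|\,X_0]$ is nonzero. The time marginals of $gP$
form a bounded solution. It vanishes at time $0$, and its integral against
$\varphi$ at time $t$ is $\E g^2>0$.

(b) The average of two generalized flows is deterministic, so they are equal. Call
this flow $P$. The time marginals of $f_0(X_0)P$ form a solution, hence
$f(t,X_t)=\E[f_0(X_0)\,|\,X_t]$. A solution on $[0,t]$ which vanishes at time $t$
can be extended by zero, so backward uniqueness holds on $[0,t]$. By (a), with time
reversed, $X_0$ is a function of $X_t$. Thus $f(t,X_t)=f_0(X_0)$, and $L^2$ norms
are conserved. Finally $f^\kappa(1)\rightharpoonup f(1)$ by uniqueness, and so
$\liminf\|f^\kappa(1)\|_{L^2}\geq\|f_0\|_{L^2}$.

(c) Let $(\varphi_i)$ be dense in $L^1([0,1]\times\T^d)$. Consider the fields which
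admit a solution with $f(0)=0$, $|f|\leq1$ and $|\int f\varphi_i|\geq1$. By weak
compactness they form a closed set, and forward uniqueness fails exactly on the
union over $i$. Backward uniqueness is treated in the same way. For anomalous
dissipation it suffices, by $L^2$ contractivity, to test a countable $L^2$-dense
set of bounded data. For each of them $\|f^\kappa(1)\|_{L^2}$ is continuous in
$(\kappa,b)$.
\end{proof}

\end{document}
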